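\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\F}{\mathbb F_2}
\newcommand{\Oh}{\mathcal O}
\newcommand{\spn}[1]{\langle #1\rangle}
\title{Finding vertex-minors is fixed-parameter tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides in time $\Oh_H(n^d)$ whether an $n$-vertex graph has a vertex-minor isomorphic to a graph $H$. The exponent $d$ is an absolute constant, and neither graph is restricted. This proves a conjecture of Barabash, Geelen, McCarty, McFarland, and Wollan, and in particular answers a question asked by Oum in 2005.

The algorithm deletes irrelevant vertices, but it does not rely on a structure theorem for graphs with a forbidden vertex-minor. It grows an induced subgraph which remains a bounded-rank perturbation of a circle graph. Once this subgraph cannot grow, we either find a small separation or reduce the search for $H$ to boundedly many problems of bounded rank-width.
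\end{abstract}

\part{Extended abstract}
\section{Introduction}

\emph{Locally complementing} at a vertex exchanges the edges and non-edges among its neighbors. The \emph{vertex-minors} of a graph are the graphs reachable by local complementations and vertex deletions. They are to rank-width what minors are to treewidth, and they describe which quantum graph states can be extracted from a given one by single-qubit Clifford operations and Pauli measurements.

Robertson and Seymour \cite{RS13} showed how to test for an $H$ minor in time $\Oh_H(n^3)$. For vertex-minors, Oum asked in 2005 whether each fixed $H$ can be tested in polynomial time. Barabash, Geelen, McCarty, McFarland, and Wollan \cite[Section~2]{B} conjectured that the problem is even \emph{fixed-parameter tractable} (FPT), so that the exponent does not depend on $H$.

\subsection*{Main theorem}

We prove this conjecture.

\begin{theorem}\label{main}
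There are a constant $d$ and a deterministic algorithm which, given a graph $H$ and an $n$-vertex graph $G$, decides in time $\Oh_H(n^d)$ whether $G$ has a vertex-minor isomorphic to $H$.
\end{theorem}

Thus one exponent suffices to recognize every class defined by finitely many forbidden vertex-minors. The problem is NP-complete when $H$ is part of the input \cite{DHW}, so polynomial dependence on $H$ cannot be expected.

\subsection*{Earlier work}

Courcelle and Oum \cite{CO} solved the problem for hosts of bounded rank-width. With the grid theorem of Geelen, Kwon, McCarty, and Wollan \cite{GKMW}, this covers every target $H$ which is a circle graph. The closest earlier result is \cite{B}. It treats circle graphs with boundedly many apex vertices, for a variant of vertex-minors that fixes the apices and ignores the edges among them. We use a theorem on full immersions from that paper (Theorem~\ref{cited}), which builds on McCarty's thesis \cite{M}.

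Geelen, McCarty, and Wollan have announced a structure theorem for forbidden vertex-minors, and \cite{B} suggests it as a route to Theorem~\ref{main}. We do not use that theorem, but the idea of growing a perturbed circle graph one vertex at a time comes from their program.

\section{Overview of the algorithm}

If $G$ has every graph on sufficiently many vertices as a vertex-minor, then the answer is yes. So we may assume that $G$ is not ``universal'' in this sense. We may also assume that it has large rank-width. The grid theorem then supplies a circle graph whose $4$-regular tour graph is an expander of large girth.

\subsection*{Growing a frame}
We add vertices to this circle graph for as long as no short linear dependency appears, and call the result a \emph{frame}. Each new vertex can increase the rank of the perturbation needed to recover a circle graph. Our main tool, Proposition~\ref{nearnetwork}, brings this rank back below a fixed bound. The absence of short dependencies forces the tour graph to stay highly connected, however often we alter it.

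\subsection*{Searching the rest of the graph}
Up to a space of bounded dimension, each vertex outside a maximal frame attaches to two edges of the tour graph, and each edge lies in boundedly many of these pairs. An analogue of the Unique Linkage Theorem \cite{RS21}, Theorem~\ref{vital}, shows that a copy of $H$ needs only boundedly many pairs. By coloring the pairs, we may keep only some bounded clusters of them, called \emph{places}, which are far apart.

If the graph attached to the places has bounded rank-width, then we compute a representative for each way that a tuple of places can behave. A frame vertex far from all representatives can be deleted. Otherwise, we either enlarge the frame or find a small separation and continue on one side.

\part{The structural tools}
\section{Preliminaries}

All linear algebra is over $\F$, and sets are identified with their indicator vectors. A \emph{graph} is a symmetric matrix; its diagonal has no effect on vertex-minors. ``Bounded'' and ``large'' refer to computable functions of the parameters in the statement being proved.

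\subsection*{Systems}
We use Bouchet's isotropic systems \cite{Bou1,Bou2}. For each element $v$, let $K_v$ be a $2$-dimensional space with a nonzero alternating form, and let $K_V$ be the orthogonal sum over $v\in V$. A \emph{system} on $V$ is a subspace $L=L^\perp$ of $K_V$. The three nonzero vectors of $K_v$ are the \emph{directions} at $v$. Removing $v$ in direction $\xi$ gives $L/\xi=(L+\spn\xi)\cap K_{V-v}$. Repeating this gives a \emph{minor} $L/s$. Isomorphisms may change the basis of each $K_v$, but minors are not taken up to isomorphism unless we say so.

Given bases $x_v,z_v$, let $L(G)$ be spanned by the vectors $x_v+\sum_wG_{vw}z_w$. The following facts are standard. Up to isomorphism, minors of $L(G)$ correspond to vertex-minors of $G$, and $L(G)/z_v=L(G-v)$. A set $s$ of directions at distinct elements is \emph{nondegenerate} if $\spn s\cap L=0$. Every minor arises from a nondegenerate set, and every nondegenerate set extends to one with a direction at every element. Taking these as the $z_v$ expresses $L$ as $L(G')$ for a graph $G'$. We call this \emph{rebasing}.

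The cut-rank is $\rho(X)=|X|-\dim(L\cap K_X)$, and $\kappa(X,Y)$ is the least cut-rank of a set containing $X$ and avoiding $Y$. The \emph{distance} between two systems on $V$ is the codimension of their intersection in either. It is a metric, does not increase when the same direction is removed from both, and bounds the difference of their cut-ranks. The distance from $L(G)$ to $L(G')$ is the rank of $G+G'$.

A system or graph is \emph{$h$-universal} if it has a minor isomorphic to every $h$-vertex graph. We use the next lemma constantly; compare \cite{C}.

\begin{lemma}\label{perturb}
For all $h,r$ there is $h'$ such that every system within distance $r$ of an $h'$-universal system is $h$-universal.
\end{lemma}
\begin{proof}
Take a graph $F$ such that, after deleting any $r$ vertices, every $4^r$-coloring has a class containing all $h$-vertex graphs as induced subgraphs. Suitable lexicographic powers have this property. Let $h'=|V(F)|$. Our system has a minor within distance $r$ of $L(F)$. Removing at most $r$ elements makes the remaining $z_v$ nondegenerate. The result is $L(F'+P)$, with $F'$ the remaining part of $F$ and $P$ of rank at most $2r$. On a class of equal rows, $P$ is constant.
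\end{proof}

\begin{lemma}\label{two}
\emph{(a)} If $v\notin X\cup Y$, then at most one direction at $v$ decreases $\kappa(X,Y)$.
\emph{(b)} If $W\subseteq W^\perp$ is supported away from $v$, then at most one direction at $v$ lies in $L+W$. Every direction $\xi\notin L+W$ satisfies $(L/\xi)\cap W=L\cap W$.
\end{lemma}
\begin{proof}
Part (a) is Oum's linking theorem \cite{O}; see also \cite[Section~4]{GKMW}. For (b), two such directions would give non-orthogonal vectors of $L$. The last assertion follows from the definition of $L/\xi$.
\end{proof}

\begin{lemma}[Thinning]\label{thin}
Let $X,Y$ be disjoint, and let $D$ avoid $T\cup X\cup Y$. In polynomial time we can rebase $G$ inside $D$, obtaining $G'$, and find $D'\subseteq D$ such that:
$G'[T]=G[T]$; the vertices of $D'$ have distinct neighborhoods in $T$; and $\kappa(X,Y)$ is the same in $G'[X\cup Y\cup D']$ as in $G[X\cup Y\cup D]$. Each neighborhood in $T$ changes by a sum of neighborhoods of vertices of $D$.
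\end{lemma}
\begin{proof}
Start with $D'=D$, and suppose $y,y'\in D'$ have the same neighborhood in $T$. Add a diagonal $(a,a')$ to $G[\{y,y'\}]$ to make a permutation matrix $B$. Rebasing with the directions $x_y+az_y$ and $x_{y'}+a'z_{y'}$ replaces the rest of the graph by the Schur complement of $B$. This fixes $G[T]$, since the entries of $B^{-1}$ sum to zero. By Lemma~\ref{two}, deleting $y$ preserves $\kappa$ either before or after this rebasing. Keep that graph, drop $y$ from $D'$, and repeat.
\end{proof}

\begin{lemma}\label{sun}
A family of sets of size at most $w$ either contains a sunflower with $n$ petals, each of size at least three, or has a set $D$, of size bounded in terms of $n,w$, with $|F\setminus D|\le2$ for every member $F$.
\end{lemma}
\begin{proof}
Greedily choose members having three elements outside the earlier choices. If this continues for long, apply the sunflower lemma and discard the earliest member of the sunflower.
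\end{proof}

\subsection*{Networks and boxes}
A \emph{network} is a $4$-regular multigraph whose edges may have loose ends, called \emph{legs}. An edge with two loose ends is a \emph{line}, and a network consisting of lines is a \emph{matching}. A connected network without legs is a \emph{tour graph}.

A \emph{box} with legs $\partial$ and elements $X$ is a subspace $J=J^\perp$ of $\F^\partial\oplus K_X$, with the dot product on $\F^\partial$. The legs play the role of Majorana modes \cite{BTL}. The \emph{composition} $J\circ J'$ consists of the pairs of vectors that agree on the shared coordinates, with those coordinates erased. It is again a box. Minors, distance, and Lemma~\ref{two}(b) extend to boxes. Composition commutes with removing unshared elements and does not increase distance.

In a network $N$, identify $K_v$ in any way with the even sets of half-edges at $v$, modulo the full set. Directions become the three ways to split off $v$. An edge set $C$ with even degree at each vertex determines a vector $\pi(C)\in K_{V(N)}$ and a set of legs. These pairs form a box $L(N)$, and minors of $L(N)$ correspond to splitting off \cite{Bou1}. We often write $N$ for $L(N)$.

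Let $\Gamma$ be a tour graph on $U$ and let $X\subseteq U$. Regard $\Gamma-X$ as a network with legs $\delta(X)$. If a system $L$ on a superset of $U$ contains $\pi(C)$ for all cycles $C$ of $\Gamma-X$, then
\begin{equation}\label{factor}
L=J\circ(\Gamma-X),
\end{equation}
where $J$ is the composition of $L$ and $\Gamma-X$ along $U\setminus X$. Indeed, the right side contains $L$ and has the same dimension. The vectors of $J$ with no legs are the vectors of $L$ vanishing on $U\setminus X$.

\subsection*{Labels and polygons}
If the $z_v$ form an Euler tour of $\Gamma$, draw the tour as a circle with one chord per vertex. Then $L(\Gamma)=L(A_\Gamma)$, where $A_\Gamma$ is the resulting circle graph. Any diagonal can be obtained by choosing the $x_v$.

A \emph{label} is a linear functional on $L(\Gamma)$. Each has the form $\pi(C)\mapsto|C\cap F|$ for an edge set $F$ of even size, unique up to adding cuts. Its \emph{weight} is the least size of such an $F$. A vector $u\in K_U$ has label $\spn{u,\cdot}$; for a direction, this is a sum of two adjacent edges. A vertex $y\notin U$ of a graph $G$ has the label of $\sum_{u\in U}G_{yu}z_u$, which determines its neighborhood in $U$.

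A \emph{polygon} is an even set of points on the circle. Two disjoint polygons \emph{cross} if an odd number of pairs, one point from each, have the first polygon's point earlier. A polygon with one point on each edge of $F$ crosses exactly the chords adjacent to a vertex with label $F$.

\subsection*{Algorithmic aspects}
We compute $\kappa$ by submodular minimization. Finding a minimum representative of a label of bounded weight is FPT, by edge bipartization \cite{Guo}. Statements about minors of bounded size are expressible in monadic second-order logic with parity. So at bounded rank-width we can decide them and find witnesses in FPT time \cite{OS,CO}.

The grid theorem \cite{GKMW} says that each circle graph is a vertex-minor of every graph of sufficiently large rank-width. The threshold can be found by search, since vertex-minor-minimal graphs of given rank-width have computably bounded size \cite{O}. To find such a vertex-minor, first delete vertices until the rank-width reaches the threshold.

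\section{Vital minors}

\begin{theorem}\label{vital}
Let $N$ be a minor of $L$ on a set $Q$ of $k$ elements. Suppose every $v\notin Q$ has a direction $\xi_v$ such that $N$ is not a minor of $L/\xi_v$. Then the rank-width of $L$ is bounded in terms of $k$.
\end{theorem}
\begin{proof}
Rebase so that $L=L(G)$, $N=L(G[Q])$, and $x_v=\xi_v$. Sort the vertices outside $Q$ into \emph{classes} by their neighborhood in $Q$ and their diagonal entry. A vector is \emph{balanced} if it is even on each class. We use the following fact.
\begin{quote}
$(*)$ There is no set $S$ avoiding $Q$, with a diagonal matrix $D$ on $S$ having some diagonal entry zero, such that every column of $G[S,Q]$ is $(G[S]+D)u$ for a balanced $u$.
\end{quote}
Otherwise, as $G[Q,S]u=0$, we obtain $N$ by using $x_v+D_{vv}z_v$ on $S$ and $z_v$ elsewhere. This uses a forbidden direction.

Apply $(*)$ with $D=0$ to two vertices of a class: $G$ is constant on each class. Apply it to two vertices from each of two classes: no $2\times2$ identity matrix occurs between them. So inclusion of neighborhoods in a class $b$ is a linear preorder $\le_b$ on every class.

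\begin{claim}
The classes can be partitioned into boundedly many \emph{cells}, on each of which any two of these preorders are weakly increasing or weakly decreasing in one another.
\end{claim}
\begin{proof}
Fix distinct classes $a,b,c$. It suffices to show that every nonempty subset of $a$ has a member which is extreme in both $\le_b$ and $\le_c$. Peeling off such members then splits $a$ into four monotone parts, and we take a common refinement.

Otherwise, let $y_1,y_2$ be least and greatest in $\le_c$, and $y_3,y_4$ least and greatest in $\le_b$. Each pair lies strictly between the other pair in the latter's order. Choose $v,v'\in b$ and $w,w'\in c$ whose neighborhoods among the $y_i$ have index sets $124$, $4$, $234$, and $2$. On these eight vertices, $G$ maps $y_3+y_4$ to $v+v'$, maps $y_1+y_2$ to $w+w'$, and maps $y_1+y_3$ to $v+w$. It maps $v+v'+w+w'$ to $\sum y_i$ plus a vector which, by symmetry, has the same parity on $b$ as on $c$. So all three class indicators are images of balanced vectors, contrary to $(*)$.
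\end{proof}

A vertex outside $Q$ \emph{splits} a set if it has both a neighbor and a non-neighbor there. For a subset $I$ of a cell, build a tree of \emph{groups} with root $I$. For each group $Y$ and each cell, the vertices of that cell which split $Y$ but no proper ancestor of $Y$ form a child of $Y$, if there are any.

\begin{claim}
This tree has depth at most $2^k$.
\end{claim}
\begin{proof}
Otherwise take a branch $Y_0,\dots,Y_{2^k+1}$. The groups after $Y_0$ are disjoint. For $1\le i\le2^k$, let $d_i$ be a least and a greatest member of $Y_i$ in the order given by the class of $Y_{i+1}$. Both members of $d_{i+1}$ split $d_i$, and no member of a later pair does. By symmetry of $G$, the vector $Gd_i$ is constant on every $d_j$, with value $B_{ji}$, say. Here $B_{ii}=0$, $B_{i+1,i}=1$, and $B_{ji}=0$ for $j>i+1$.

If $B_{ji}=1$ with $j<i$, minimize $i-j$. On the indices $j,\dots,i$, the matrix $B$ is then a cyclic permutation, contrary to $(*)$. So $B$ is a shift matrix. Let $u_i$ be the neighborhood in $Q$ of the members of $d_i$. Some interval has $u_i+\dots+u_j=0$. Let $S$ consist of $d_i,\dots,d_{j-1}$, with $D=1$, and one member of $d_j$, with $D=0$. A column with entries $c_i,\dots,c_j$ is the image of $\sum_{l=i}^{j-1}(c_i+\dots+c_l)d_l$. This contradicts $(*)$.
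\end{proof}

Let $m$ bound the number of sequences of at most $2^k$ cells. The union $X(I)$ of the groups has cut-rank at most $m$ in $G-Q$, since no other vertex splits a group.

Call two subsets of a cell \emph{separated} if one is strictly below the other in some $\le_b$. Then one is weakly below the other in every $\le_c$. Hence the vertices splitting them in any given cell again form separated sets. So separated roots have disjoint groups along each sequence of cells. For pairwise separated roots $I$, each vertex therefore lies in at most $m$ of the sets $X(I)$.

If the rank-width is large, then $G-Q$ has a large set $W$ with $\rho(X)\ge\min(|W\cap X|,|W\setminus X|)$ for all $X$ \cite{OS}. We may take $W$ inside a cell. It contains no twins, so some $\le_b$ takes many values on it. Choose $m+1$ pairwise separated subsets of $W$ of size $m+1$. Each resulting $X(I)$ misses at most $m$ vertices of $W$. Some vertex thus lies in all of them, a contradiction.
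\end{proof}

\section{Boxes that are not universal}

A box is \emph{$h$-universal} if its composition with some network on the same legs is. Non-universality passes to minors, to compositions with networks, and, with a larger $h$, to boxes at bounded distance. The \emph{defect} of a box $J$ with elements $X$ is $\dim(J\cap K_X)$. This section proves our main tool.

\begin{proposition}\label{nearnetwork}
For all $h,b$ there is $p$ such that every box of defect at most $b$ which is not $h$-universal is within distance $p$ of a network.
\end{proposition}

It is essential that $p$ does not depend on the number of legs.

\subsection*{Apex boxes}
An \emph{apex box} over a matching $M$ is a box $J$ in which the $z_v$ are nondegenerate and $J/\{z_v\}=M$. For each line $a$, it has a unique vector $a+\sum_{v:a\in\varphi_v}z_v$. This defines an even set of lines $\varphi_v$, the \emph{label} of $v$. If $g_v$ contains one leg from each line of $\varphi_v$, then $J$ also has a unique vector
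\[x_v+g_v+\textstyle\sum_wE_{vw}z_w.\]
Orient each line, take $g_v$ to consist of heads, and join the lines cyclically in any order. This composition with a matching gives the graph with entries
\begin{equation}\label{order}
E_{vw}+|\{(a,a')\in\varphi_v\times\varphi_w:a<a'\}|.
\end{equation}
We can add a fixed even set $\psi$ to the labels of a set $S$ of elements at a cost of at most two in distance. Use the isometry $u\mapsto u+\spn{u,g}z+\spn{u,z}g$, where $z=\sum_{v\in S}z_v$ and $g$ has one leg from each line of $\psi$.

A \emph{private block} for $v$ is a set of lines meeting $\varphi_v$ oddly and all other labels evenly.

\begin{lemma}\label{three}
Consider an apex box with many elements.
\emph{(a)} If the elements have disjoint private blocks, then some composition with a matching has large rank-width.
\emph{(b)} If each has three private blocks, all disjoint, then the box is $h$-universal.
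\emph{(c)} If the labels are disjoint pairs and $E$ has a cut of large rank, then the box is $h$-universal.
\end{lemma}
\begin{proof}
In \eqref{order}, exchanging consecutive private blocks of $v$ and $w$ toggles only the edge $vw$. List the first blocks consecutively, and likewise the second and third, always in the same order. By Ramsey's theorem, restrict to a clique or an independent set. Reordering one list adds the inversion graph of any permutation, and reversing it takes the complement. Permutation graphs have unbounded rank-width, proving (a).

With three lists we get, up to isomorphism, any sum of two permutation graphs. This includes the graph obtained by subdividing every edge of any given graph twice, since that is a sum of two star forests. A subdivision has the original graph as a vertex-minor, proving (b).

For (c), formula \eqref{order} gives $E+C$ for every circle graph $C$, and so for every forest $C$. A matrix of large rank contains a large identity, complemented identity, or all-ones triangular matrix \cite{D}. After applying Ramsey's theorem and changing $E$ by rank at most two, we have independent sets $\{y_i\}$ and $\{y'_i\}$, for $i\le n$, with $y_i\sim y'_j$ exactly when $i=j$, or exactly when $i\ge j$. Keep $y'_j$ only for even $j>n/2$. Many $y_i$ are now isolated.

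For each such $j$, use $C$ to join a fresh isolated vertex $u_j$ to $y_j$ and $y_{j-1}$. Pivot on $u_jy_{j-1}$ and delete both ends. This leaves an induced matching of the edges $y_jy'_j$. By also putting into $C$ disjoint stars, from further isolated vertices to the ends of this matching, we get the twice-subdivided version of any $h$-vertex graph.
\end{proof}

\begin{lemma}\label{boxpairs}
If an apex box is not $h$-universal, then there is a space $\Psi$ of bounded dimension such that each $\varphi_v$ differs from a member of $\Psi$ by a set $F_v$ of at most two lines.
\end{lemma}
\begin{proof}
Let $n$ suffice in Lemma~\ref{three}(b). Take a maximal family of labels whose nonempty sums all have size at least $3n^2$. Suppose it has $n$ members. Their incidence vectors on the lines span $\F^n$ even after fewer than $3n^2$ lines are discarded. So, after removing all other elements, we can greedily choose three private blocks of size at most $n$ for each member, a contradiction. Thus every label is within $3n^2$ of a space of dimension less than $n$.

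Apply Lemma~\ref{sun} to the differences. A large sunflower with petals of size at least three has a large subfamily using the same member of that space. Replace their common part by at most one line outside the petals. This has bounded cost and contradicts Lemma~\ref{three}(b).
\end{proof}

\begin{lemma}\label{nearmatching}
There is $q=q(h)$ such that every box $D$ without elements which is not $h$-universal is within distance $q$ of a matching.
\end{lemma}
\begin{proof}
Let $M$ be a nearest matching. Map each vector to the set of lines it meets oddly, and let $\Phi$ be the image of $D$. Then $\dim\Phi$ is the distance from $D$ to $M$. Choose a set $B$ of lines and a basis $(\varphi_b:b\in B)$ of $\Phi$ with $\varphi_b\cap B=\{b\}$. For each $b$, attach a new vertex to the two legs of $b$ and to two new legs. Its $z$-direction closes up $b$. This gives an apex box with labels $\varphi_b$, the new line replacing $b$.

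Suppose $|B|$ is large. By Lemma~\ref{boxpairs} and the sunflower lemma, $\Phi$ contains many sets $\psi+F_i$ with the $F_i$ disjoint pairs. (If the petals are singletons, add two at a time.) Let $\ell_i\in D$ map to $\psi+F_i$, let $w$ map to $\psi$, and let $g_i$ have one leg from each line of $F_i$. Then $\mu_i=\ell_i+w+g_i$ lies in $M$. Put $a_{ij}=\spn{\mu_i,g_j}$.

We may assume $\spn{w,\ell_i}$ is constant, so that $\spn{\ell_i,\ell_j}=0$ gives $a_{ij}=a_{ji}$. By Ramsey's theorem, take three indices with constant off-diagonal entries. Adding a line of $F_i$ to $g_i$ changes only $a_{ii}$, so we may make all nine entries equal. Form $M'$ by re-pairing the four legs of each $F_i$ so that $g_i$ is a line. Then $M'$ contains $D\cap M\cap w^\perp$, as well as $\ell_1+\ell_2$ and $\ell_1+\ell_3$. These two vectors are independent modulo $M$, so $M'$ is nearer to $D$, a contradiction.
\end{proof}

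\subsection*{Peeling off vertices}

\begin{lemma}\label{relations}
For all $h,b,m$, the following holds if $J$ has defect at most $b$, has sufficiently many legs, and is not $h$-universal. There are $m$ vectors $a_i+\xi_i$, congruent modulo $J$, where the $a_i$ are disjoint pairs of legs and the $\xi_i$ are zero or directions at distinct elements.
\end{lemma}
\begin{proof}
By the pigeonhole principle, it suffices to find many such vectors for a box at bounded distance from $J$. Removing all elements gives a box within distance $q$ of a matching $M$. Replace $J$ by $(J\cap a^\perp)+\spn a$ for at most $q$ lines $a$, and choose the $z_v$ suitably. We now have an apex box over $M$, to which we apply Lemma~\ref{boxpairs}.

A set of labels summing to zero gives a vector of $J$ with no legs and with that set as its $x$-part. So the relations among the $F_v$ have bounded dimension. In particular, the number of elements exceeds the number of lines by a bounded amount at most.

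For each line $a$, the vector $a+\sum_{v:a\in F_v}z_v$ lies in one of boundedly many cosets of $J$. We are done if many lines lie in at most one $F_v$. Otherwise, counting incidences shows that there are many elements, and that all but boundedly many have $|F_v|=2$ and share each line with one other element, a different one for each line. At bounded cost, remove the exceptions and change the remaining labels to exactly $F_v$.

Let $N[v]$ consist of $v$ and the elements sharing a line with it. By changing $g_v$ and adding $z_v$ to $x_v$, we can prescribe $E_{vw}$ for $w\in N[v]$. So it suffices to find many rows of $E$, with disjoint sets $N[v]$, each agreeing with one common vector outside $N[v]$. Otherwise, Ramsey's theorem gives many elements with disjoint sets $N[v]$ whose rows differ, for each pair $v,v'$, outside $N[v]\cup N[v']$. Choose one witnessing column per pair. A small random subfamily $I$ has all its witnesses outside $N[I]$, with positive probability. Its rows therefore have large rank outside $N[I]$. Split those columns into three sets, each with disjoint labels. One of them contradicts Lemma~\ref{three}(c).
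\end{proof}

\begin{proof}[Proof of Proposition~\ref{nearnetwork}]
Let $m=2^{q+1}+1$. A \emph{$t$-marking} of $J$ is a set $\Pi$ of disjoint pairs of legs which spans dimension $t$ modulo $J$, and which contains $m$ representatives of each vector in some basis of this span.

First, $t\le q$. By Lemma~\ref{two}(b), we can remove all elements without creating relations among $\Pi$. The resulting box is within distance $q$ of a matching $M$. Among $m$ congruent pairs, some three have their pairwise sums in $M$, and so are lines of $M$. We obtain $t$ lines independent modulo the box, as required.

Let $J_\Pi$ be obtained by joining the two legs of each pair in $\Pi$. We prove that its distance from a network is bounded in terms of $h,b,t$. Use downward induction on $t$, for all $b$, and then induction on the number of elements and unmarked legs. The case $\Pi=\emptyset$ is the proposition.

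If $J_\Pi$ contains a pair $a$, then $a$ is a direct summand. Add it to $\Pi$.

Suppose next that $J_\Pi$ contains $a+\xi$, with $\xi$ a direction at $v$. Choose another direction $\eta\notin J+\spn\Pi$ at $v$. Then $\Pi$ is a $t$-marking of $J/\eta$. Its defect is at most $b$, since orthogonality forbids a vector of $J$ with no legs and with $v$-component $\eta$. Moreover, $J_\Pi$ is spanned by $a+\xi$ and the vectors $\ell+\spn{\ell,a}\eta$, for $\ell\in(J/\eta)_\Pi$. So it is obtained from $(J/\eta)_\Pi$ by passing the two legs of $a$ through a new vertex $v$. Induction applies with no increase in distance.

Assume that neither case occurs. The defect of $J_\Pi$ is at most $b+t$. If it has boundedly many legs, it thus has boundedly many elements, and we are done. Otherwise Lemma~\ref{relations} gives many congruent vectors $u_i=a_i+\xi_i$, none in $J_\Pi$. By the pigeonhole principle they may be taken congruent modulo $J$. The vectors of $J+\spn{\Pi,u_1}$ with no legs form a space of dimension at most $b+t+1$. So among $b+t+2$ disjoint groups of $m$ indices, one has no nonzero sum of its $\xi_i$ in that space. Remove those $\xi_i$ and add those $a_i$ to $\Pi$. This gives a $(t+1)$-marking of a box with defect at most $b+m$. It changes $J_\Pi$ by distance at most $2m$, once the new pairs are restored as lines and the removed elements as vertices with two loops. Induction completes the proof.
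\end{proof}

\section{Routing in robust tour graphs}

For $g\gg p$, a tour graph is \emph{$(g,p)$-robust} if it has at least $10g$ vertices and:
\begin{itemize}
\item[(R1)] every cut of size $j\le g$ has a side with at most $j+2p+2$ vertices;
\item[(R2)] the cycles of length at most $g$ span a space of dimension at most $p$.
\end{itemize}
Throughout, $g$ is large in terms of the other parameters. By (R2), cycles of length at most $\ell\le g$ cover at most $p\ell$ edges.

A \emph{hull} of a bounded vertex set $A$ is a set $X\supseteq A$ minimizing $|\delta(X)|$ subject to $|X|\le2g$. By (R1) and minimality, $|X|\le4|A|+2p+2$, every component of $\Gamma[X]$ meets $A$, and $\Gamma-X$ is connected. Hulls are thus determined by a bounded neighborhood of $A$.

Edge sets $F_1,\dots,F_r$ give each edge a \emph{value} in $\F^r$. Splitting off adds values, and \emph{shifting} adds one value to all four half-edges at a vertex. A network \emph{fully immerses} each network obtained by these operations, with the legs fixed and no closed trail discarded. The total value is invariant.

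\begin{theorem}[{\cite[Sections 15--18]{B}}]\label{cited}
For every $K$ and every tour graph $N$ with values in $\F^r$, there is a computable $w$ with the following property. Let $\Gamma$ be a $4$-edge-connected tour graph with treewidth at least $w$ and the same total value. Then either $\Gamma$ fully immerses $N$, or there is a set $X$ with $|\delta(X)|\le w$, and with more than $|\delta(X)|+K$ vertices outside it, such that after shifting, some nonzero functional vanishes on the values of all edges with no end in $X$.
\end{theorem}

In the terminology of \cite{B}, find and clean a grid, and apply the proposition on multiple signatures with $\psi(x)=x+K'$ for large $K'$. If some signature is not made rich, it gives $X$. Otherwise grid universality applies. It yields $N$, because we can put $V(N)$ on the diagonal of a grid, run its half-edges straight to the boundary, and join them by outside edges.

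We need a rooted version. The uncrossing in its proof follows \cite[Section~18]{B}.

\begin{lemma}[Routing]\label{route}
For all $k,p$ there is $w$ with the following property. Let $\Gamma$ be $(g,p)$-robust and let $X$ be a hull with $|\delta(X)|\le k$. Let values be given by $r\le k$ even edge sets whose nonempty sums have weight at least $w$. Then $\Gamma-X$ fully immerses every connected network $N'$ with the same legs, the same total value, and at most $k$ vertices.
\end{lemma}
\begin{proof}
Any two connected networks with the same legs and total value zero are fully immersed by a third. For each leg, take a vertex joining it to the corresponding legs of both networks and to a spare half-edge, and pair up the spares. Either network can be selected. The other then forms a closed trail of value zero, which we insert into a leg.

Put $c=|\delta(X)|$ and $b=2c+3$. Let $D$ be connected, with $b$ inputs and $b$ outputs, and fully immerse all connected networks with these legs, total value zero, and at most $k+b^2$ vertices. In particular, $D$ splits into $b$ pairwise intersecting trails, the $i$th running from input $i$ to output $i$. Join many copies of $D$ in a ring $N$, giving closed trails $W_1,\dots,W_b$.

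By (R1) and (R2), splitting off boundedly many vertices makes $\Gamma$ $4$-edge-connected. By (R1), it has large treewidth, and the second outcome of Theorem~\ref{cited} would give a sum of bounded weight. So $\Gamma$ fully immerses $N$. Regard the $W_i$ as trails of $\Gamma$.

Call a set \emph{small} if its cut has size less than $b$ and it avoids some $W_i$. It then avoids every $W_i$ that its cut misses. The set $X$ is small, and since it is a hull, every small superset has a cut of size at least $c$. Split off vertices outside $X\cup V(N)$ according to the immersion, for as long as this remains true. Each vertex that cannot be split off lies in a small superset of $X$ with cut size exactly $c$. By submodularity, such sets are closed under union. Let $X^*$ be the largest.

Every copy of $D$ whose image meets $X^*$ contains an edge of $\delta(X^*)$. So some copy avoids $X^*$, and is now an actual subgraph. A set avoiding this copy with cut size less than $c$ is small. By Menger's theorem, $c$ edge-disjoint paths thus join $X$ to the copy. Split off every vertex outside $X$ and this copy, following these paths and absorbing any closed trails. The legs of $X$ are now joined to $c$ legs of $D$, and the other legs of $D$ are paired. Insert the pairing edges in series into an edge of $N'$, and adjust values on the legs. What $D$ must supply is then a network of total value zero, which at most $b$ extra vertices make connected. So $D$ fully immerses it.
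\end{proof}

Taking $r=0$ shows that if the box $J$ in \eqref{factor} is $h$-universal, then so is $L$. Indeed, each target uses a network with at most $h$ vertices, and boundedly many more make it connected.

\begin{lemma}\label{rich}
For all $h,k,p$ there is $w$ with the following property. Let $\Gamma$ and $X$ be as above, let $L$ be a system on a superset of $V(\Gamma)$, and let $\Phi$ be the space of labels vanishing on $L\cap L(\Gamma)$. Suppose $\dim\Phi\le k$, a subspace $\Phi_0$ is represented inside $\Gamma[X]$, and every label in $\Phi\setminus\Phi_0$ has weight at least $w$. If $\dim(\Phi/\Phi_0)\ge h$, then $L$ is $h$-universal.
\end{lemma}
\begin{proof}
Define values using a complement of $\Phi_0$. By Lemma~\ref{route}, some directions $s$ turn $\Gamma-X$ into a connected network with loops whose values are the basis vectors and their pairwise sums. No nonzero member of $\Phi$ vanishes on all cycles of $\Gamma/s$.

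If $C$ is a sum of such cycles and $\pi(C)+\sigma\in L$ with $\sigma\in\spn s$, then the label of $\sigma$ lies in $\Phi$ and vanishes on these cycles. Hence $\sigma\in L(\Gamma)\cap\spn s=0$. Consequently the directions given by the loops satisfy, modulo $L/s$, exactly the linear relations that their values do.

Keep directions $\xi_1,\dots,\xi_h$ that are independent, together with directions $\xi_{ij}\equiv\xi_i+\xi_j$. Remove all other elements using Lemma~\ref{two}(b). Rebase with $z_i=\xi_i$ and $x_{ij}=\xi_{ij}$. Now $ij$ is adjacent to exactly $i$ and $j$, so local complementations produce any graph on $1,\dots,h$.
\end{proof}

To apply these lemmas we use a \emph{gap}. Given a label space $\Phi$ of bounded dimension, take rapidly increasing thresholds $w_i$, and consider the span of the labels of weight less than $w_i$. Two consecutive spans agree. This subspace $\Phi_0$ has a basis of bounded weight, and all other labels have weight as large as we wish in terms of that basis.

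\begin{lemma}\label{same}
For all $k,p$ there are $w,\ell$ with the following property. Take two $(g,p)$-robust tour graphs. Add to each circle at most $k$ \emph{terminals}: some chords, and some polygons whose nonempty sums have weight at least $w$. Suppose the radius-$\ell$ neighborhoods of the ends of the terminal chords are isomorphic, respecting all terminal points and the bases at the terminal chords. Then the two crossing graphs have the same minors on the terminals and at most $k$ further elements, up to isomorphisms that are the identity at the terminals.
\end{lemma}
\begin{proof}
Take corresponding hulls $X$ of the ends of the edges carrying terminal chords. Regard these chords as additional vertices inside $X$. Consider a minor of the first system, given by nondegenerate directions. The closed trails that it discards outside $X$ have independent values, so there are at most $k$. By retaining $X$ and boundedly many more vertices, we may therefore assume that the minor comes from fully immersing a bounded connected network $N'$ in $\Gamma-X$.

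Use Lemma~\ref{route} in the second tour graph to obtain $N'$ with two extra loop vertices for each nonzero value. Rebase both systems along corresponding Euler tours. Apart from the loop vertices, the graphs agree except possibly among the polygons, since every other entry is determined by the tour and its values. A loop vertex of value $u$ is adjacent only to the polygons in $u$. Its removal can thus add either $0$ or $uu^{\mathsf T}$ to their matrix. The matrices $uu^{\mathsf T}$ span all symmetric matrices, so we can make the graphs agree.
\end{proof}

\part{Vertex-minor testing}
\section{Vertices outside a robust tour graph}

A \emph{representation of rank $p$} of $U\subseteq V(G)$ is a tour graph $\Gamma$ on $U$ such that $G[U]+A_\Gamma$ has rank at most $p$. In this section $\Gamma$ is such a representation, $\Gamma$ is $(g,p)$-robust, and $G$ is not $h$-universal. Replacing $G[U]$ by $A_\Gamma$ gives a graph $G^\circ$, which is not universal for a bounded parameter.

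An edge set is \emph{minimal} if it contains at most half of each cut. Subsets of minimum representatives are minimal. A \emph{pair} is a set of two edges. Given pairs $F_y$, draw a chord for each, and write $\mathrm{Cr}$ for their crossing matrix.

\begin{lemma}\label{petals}
Let $P_1,\dots,P_n$ be minimal sets of size at most $w$, and let $C$ have at most one edge. Suppose these sets are sufficiently far, in terms of $n,w,p$, from each other and from all short cycles. Add vertices $y_i$ with labels $P_i+C$ to $A_\Gamma$, with any matrix $A$ among them. Then there is an apex box on the $y_i$ whose compositions with bounded networks are minors of this graph, and in which $y_i$ has $\min(3,|P_i|)$ lines lying in no other label. If $C=\emptyset$ and all $P_i$ are pairs, then its labels are disjoint pairs and $E=A+\mathrm{Cr}$ off the diagonal.
\end{lemma}
\begin{proof}
A hull $X$ of the ends of all these edges is a forest, each component of which meets just one of the sets. Choose $\min(3,|P_i|)$ edges of $P_i$. We claim that their half-edges can be joined to $\delta(X)$ by edge-disjoint paths avoiding $P_i$.

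By Menger's theorem, it suffices to check subtrees $Y$ of $X$. Minimality gives $|\delta(Y)\setminus P_i|\ge|Y|+1$. At most $3+j$ chosen half-edges meet $Y$, where $j$ counts the chosen edges inside $Y$. This suffices unless $j=|Y|-1$. In that case, since each vertex meets at most two edges of $P_i$, we have $|\delta(Y)\setminus P_i|\ge2|Y|$, which again suffices.

Take the box from \eqref{factor}, and split off $X$ following these paths. This is an apex box, and the label of $y_i$ consists of the lines meeting $P_i+C$ oddly. Its bounded compositions are minors by Lemma~\ref{route}. Finally, if $A=\mathrm{Cr}$, then the $y_i$ are just further chords, so $E=0$ off the diagonal. Adding a matrix to $A$ adds it to $E$.
\end{proof}

Since $\Gamma$ has bounded degree and satisfies (R2), any sufficiently large family of disjoint sets of bounded size has a subfamily spaced as the lemma requires.

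\begin{lemma}\label{pairs}
There is a label space $\Psi$ of dimension at most $d_0=d_0(h,p)$, containing the labels of the columns of $G[U]+A_\Gamma$, such that each $y\notin U$ has its label in $\Psi+F_y$, where $F_y$ is empty or a pair. We can find $\Psi$ and the $F_y$ in FPT time.
\end{lemma}
\begin{proof}
Greedily choose a maximal family of labels of vertices whose nonempty sums have large weight. It is bounded, by Lemma~\ref{rich} applied in $G^\circ$. Every label differs from its span by a minimal set of bounded size. Apply Lemma~\ref{sun}. A large sunflower with petals of size at least three is impossible: after replacing a common part by at most one edge, it contradicts Lemmas~\ref{petals} and~\ref{three}(b). So each difference has at most two edges outside a bounded nonempty set $D$. Add the even subsets of $D$ and the required columns to the span. Complete any single remaining edge to a pair with a fixed edge of $D$.
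\end{proof}

We take $F_y$ to depend only on the label of $y$, and to be empty if it is a cut.

\begin{lemma}\label{far}
There is $\delta_0=\delta_0(h,p)$ with the following property. Suppose the vertices $y\in I$ have labels in $\Psi'+F_y$, where the $F_y$ are pairs at distance more than $\delta_0$ from each other. Then every cut of $G[I]+\mathrm{Cr}$ has rank bounded in terms of $h,p,\dim\Psi'$. The required $g$ does not depend on $\dim\Psi'$.
\end{lemma}
\begin{proof}
Given a cut of very large rank, restrict to a single member of $\Psi'$ on each side, and discard the pairs near short cycles. Then keep a nonsingular submatrix whose size is large in terms of $h,p$ only. Removing the two common labels changes $G^\circ$ by rank at most four. Lemmas~\ref{petals} and~\ref{three}(c) give a contradiction.
\end{proof}

\begin{lemma}\label{few}
For every $k$ there is $f=f(h,p,k)$ such that every minor $N$ of $L(G)$ with at most $k$ elements is a minor of $L(G[U\cup R])$, for some set $R$ with at most $f$ distinct labels.
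\end{lemma}
\begin{proof}
Let $Q$ be the element set of $N$, and choose $R\supseteq Q\setminus U$ minimal. For $y\in R\setminus Q$, the direction $z_y$ destroys $N$. Suppose there are many labels. Lemma~\ref{pairs} and the sunflower lemma give many vertices of $R\setminus Q$ whose labels have a common part and disjoint nonempty petals of size at most two. By Lemmas~\ref{petals} and~\ref{three}(a), some directions $s$ give a minor of large rank-width on a set of these vertices.

Remove elements outside $Q$ according to $s$ for as long as $N$ remains a minor. The resulting system still has large rank-width. But each remaining element outside $Q$ has a direction that destroys $N$. This contradicts Theorem~\ref{vital}.
\end{proof}

\section{Growing a frame}

Fix a family of $4$-regular expanders with girth tending to infinity \cite{Mor}. A \emph{mixer} in $G$ is a set $S$ such that $G[S]$ is a circle graph with one of these as its tour graph. In an internally $6$-edge-connected tour graph, $2\rho(X)\le|\delta(X)|\le16\rho(X)$ \cite[Section~20]{B}. So a large mixer satisfies $\rho(X)\ge\varepsilon\min(|X|,|S\setminus X|)$ for an absolute $\varepsilon>0$. By expansion and girth, its tour graph is $(g,0)$-robust and its system has no nonzero vector of small support. Thus, for any given $\gamma$, it also satisfies $\rho(X)\ge\min(|X|,|S\setminus X|,10\gamma)$.

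A \emph{frame} is an ordered set $U$ beginning with a large mixer $S$, such that for each initial segment $U'\supseteq S$, the system $L(G[U'])$ has no nonzero vector supported on at most $\gamma$ elements.

\begin{lemma}\label{robust}
If $\gamma\gg r$, then every representation $\Gamma$ of rank $r$ of a frame is $(\lfloor\gamma/(r+1)\rfloor,r)$-robust. Moreover, (R1) holds for all $j\le5\gamma$.
\end{lemma}
\begin{proof}
Among $r+1$ independent cycles, some nonzero sum $C$ has $\pi(C)\in L(G[U])$. So they cannot all have length at most $\gamma/(r+1)$. This gives (R2). The same holds for every initial segment containing $S$, which is represented by erasing the later chords.

Let $|\delta(X)|=j\le5\gamma$. Erasing chords does not enlarge cuts. So $X\cap S$ has cut-rank at most $j/2+r$ in $G[S]$, and we may assume $|X\cap S|\le j/2+r$. Suppose $|X|\ge m=j+2r+2$. Some initial segment contains exactly $m$ vertices of $X$. In its representation they span at least $2m-j/2=3m/2+r+1$ edges. A multigraph with $m$ vertices and $3m/2$ edges has a cycle of length $\Oh(\log m)$. Deleting one edge at a time gives $r+1$ independent cycles of length $\Oh(\log\gamma)$, a contradiction.
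\end{proof}

\begin{proposition}\label{compress}
There is $p=p(h)$ such that, for $\gamma\gg p$, the following holds. Given a representation of rank $p+2$ of a frame, in FPT time we can either find one of rank $p$ or conclude that $G$ is $h$-universal.
\end{proposition}
\begin{proof}
Suppose $G$ is not $h$-universal, and let $L=L(G[U])$. Choose a gap $\Phi_0$ in the space $\Phi$ of labels vanishing on $L\cap L(\Gamma)$. Let $X$ be a hull containing short representatives of a basis of $\Phi_0$. By Lemma~\ref{rich}, $\dim(\Phi/\Phi_0)<h$.

Let $O$ be spanned by the vectors of the cycles of $\Gamma-X$. As $\Phi_0$ vanishes on $O$, the system $L'=(L\cap O^\perp)+O$ is within distance $h$ of $L$. Write $L'=J\circ(\Gamma-X)$. By Lemmas~\ref{perturb} and~\ref{route}, $J$ is not $h'$-universal, where $h'$ depends only on $h$. Since $|X|\le\gamma$, we have $L\cap K_X=0$, so $J$ has defect at most $h$.

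By Proposition~\ref{nearnetwork}, $J$ is within distance $p'$ of a network, with $p'$ depending only on $h$. Since $X$ is bounded, exhaustive search finds this network. Gluing it to $\Gamma-X$ gives a $4$-regular graph within distance $p'+h$ of $L$. Join its components by exchanging the ends of two edges, which does not change its system. The $z_v$ now determine at most $p'+h+1$ closed trails. At most $p'+h$ further exchanges, each costing at most one, merge them into an Euler tour. So $p=2(p'+h)$ works.
\end{proof}

Fix a representation of rank $p$, and let $\Phi$ be as above. A vertex $y\notin U$ is \emph{blocked} if its label is a member of $\Phi$ plus at most $\gamma$ pairs of adjacent edges. If $y$ is not blocked, then $U+y$ is a frame. Indeed, a new vector of small support must involve $x_y$, and would express the label of $y$ in this form. Adding an isolated chord for $y$ gives a representation of rank $p+2$, to which Proposition~\ref{compress} applies.

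Blocking can be tested in FPT time. For each member of $\Phi$, look for a representative of the difference with at most $2\gamma$ edges. By (R1), only adjacent pairs within bounded distance of it need be tried.

\begin{lemma}\label{degree}
Each edge lies in boundedly many distinct pairs $F_y$ of blocked vertices, in terms of $h$ and $\gamma$.
\end{lemma}
\begin{proof}
For blocked $y$, some member of $\Psi$ differs from $F_y$ by at most $\gamma$ adjacent pairs. If $\{e,e'\}$ and $\{e,e''\}$ use the same member, then $e'+e''$ plus at most $2\gamma$ adjacent pairs is a cut. This cut has a bounded side by Lemma~\ref{robust}. Hence the edge set $e'+e''$ is a sum of boundedly many adjacent pairs, and $e''$ is within bounded distance of $e'$.
\end{proof}

\section{Irrelevant vertex}

By Lemma~\ref{perturb}, choose $h$ so that an $h$-universal graph still contains $H$ after any vertex is deleted. We choose constants depending only on $H$, in the order
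\[h\ll p\ll d_0,\delta_0\ll f\ll t\ll c\ll\delta\ll\gamma\ll\theta\ll s\ll s'.\]
Here $f$ comes from Lemma~\ref{few} with $k=|V(H)|$, and $s,s'$ are sizes of mixers.

\begin{proposition}\label{step}
Let $\rho(Y)\le4\theta$, and let $S\subseteq Y$ be a mixer of size $s$. In FPT time, after rebasing inside $Y$ without changing $G[S]$, we can do one of the following:
\begin{enumerate}
\item conclude that $G$ is $h$-universal;
\item find a vertex $v$ such that $G-v$ contains $H$ if and only if $G$ does;
\item find a cut of $G[Y]$ of rank less than $\theta$ which separates $S$ from a set $S'$, where the rank-width of $G[S']$ tends to infinity with $s'$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $G$ is $h$-universal, then any vertex satisfies (2). So we analyze the algorithm assuming that it is not, and return (1) whenever a promised bound fails.

Start with $U=S$, and add vertices of $Y$ until all the remaining ones are blocked. Maintain a representation $\Gamma$ of rank $p$, and apply Lemma~\ref{pairs}. Call the vertices of $Y\setminus U$ \emph{inner} and those outside $Y$ \emph{outer}. The outer vertices have at most $2^{4\theta}$ labels.

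\paragraph{Places.}
Join two distinct pairs of inner vertices if they are within distance $\delta$ in $\Gamma$. This graph on the pairs $F_y$ has bounded degree by Lemma~\ref{degree}. Properly color its $f$th power with boundedly many colors. A \emph{choice} consists of at most $f$ colors and at most $f$ of the pairs $F_y$ with $y$ outer. It keeps $U$, the vertices with $F_y=\emptyset$, the inner vertices with a chosen color, and the outer vertices with a chosen pair. By Lemma~\ref{few}, if $G$ contains $H$, then so does the subgraph kept by some choice.

Fix a choice. The components formed by the pairs with chosen colors are its \emph{places}. Each has at most $f$ pairs, and different places are more than $\delta$ apart.

\paragraph{Separating the tour graph from the rest.}
Write $G[U]+A_\Gamma$ as a sum of boundedly many matrices $uu^{\mathsf T}$, with $u$ in its column space. In the kept subgraph, replace $G[U]$ by $A_\Gamma$, and for each $u$ add a looped vertex with neighborhood $u$. Call this graph $\widehat G$, and count the new vertices as outer. We always remove them in direction $x$, which restores the kept subgraph. Put $R=V(\widehat G)\setminus U$.

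We now add \emph{hubs} to the circle. For each place $P$, let $T_P$ be a set of chords for a basis of the labels of its pairs. Choose a gap $\Psi_0$ in $\Psi$. Let $T_0$ consist of chords for the chosen outer pairs, boundedly many chords whose labels span at least $\Psi_0$, and polygons for a basis of a complement of $\Psi_0$. Choose the gap so that Lemma~\ref{same} applies to $T_0$ together with any $f$ places, with a margin of four in the weights. Let $t$ bound $|T_0|$ and the resulting radius.

Let $T$ be the set of all hubs and $G_1$ the crossing graph on $U\cup T$. Express the labels of $R$ as sums of hubs, by a $T\times R$ matrix $C$. Each column uses $T_0$ and at most one place, and outer columns use only $T_0$. On $T\cup R$, put
\[G_2=\begin{pmatrix}0&C\\C^{\mathsf T}&E\end{pmatrix},\qquad E=\widehat G[R]+C^{\mathsf T}G_1[T]C.\]
Then $L(\widehat G)$ is the composition of $L(G_1)$ and $L(G_2)$ along $T$, with $x$ and $z$ exchanged at each hub. Let $G_3$ be the restriction of $G_2$ to the inner vertices and $T\setminus T_0$.

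\begin{claim}\label{fc}
For every partition of the places into two sets, the connectivity $\kappa$ between their hubs in $G_3$ is less than $c$.
\end{claim}
\begin{proof}
Otherwise take a minimal set $D$ of inner vertices giving connectivity $c$. Each vertex of $D$ is avoided by some minimum separating set containing the first set of hubs. Such sets are closed under intersection, so that set of hubs itself has cut-rank $c$. The same holds for the second. Hence $D$ has neighbors in at most $2c$ places.

Apply Lemma~\ref{thin} to $D$ in $G_2$, preserving $G_2[T]$. The same directions give a rebasing $G'$ of $G$ with $G'[U]=G[U]$: at each step, the two relevant $2\times2$ matrices differ by a constant matrix. We obtain new matrices $C',E'$ and a set $D'$ with distinct columns, still giving connectivity $c$.

Apply Lemma~\ref{pairs} to $G'$, obtaining $\Psi'$ and sets $F'_y$. Let $c_y$ be the part of the column of $y$ outside $T_0$. Its label is $F'_y$ plus a member of $\Psi+\Psi'$. Classify $D'$ by this member and by the column on $T_0$. The number of classes does not depend on $c$.

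Fix $y_0$ in a class. For $y$ in that class, the edges of $c_y+c_{y_0}$, $F'_y$, and $F'_{y_0}$ sum to a cut of size at most $4cf+4$. Its small side has size much less than $\delta$, so it splits into separate cuts near the different places. Ignore the at most two places near $F'_{y_0}$. At any other place where $c_y+c_{y_0}$ is nonzero, both edges of $F'_y$ must be nearby, since its hubs have independent labels and cuts are even. So there is at most one such place $P_y$.

Thus, modulo a space whose dimension does not depend on $c$, the column of $y$ is confined to $P_y$. As the columns are distinct, boundedly many vertices have a given $P_y$, or have none. Put each $y$ on the side of its place. The resulting cut has rank at least $c$, so $E'$ has large rank across it. By the pigeonhole principle, this remains true on a set of vertices with distinct places.

The part of $c_y+c_{y_0}$ at $P_y$ differs from $F'_y$ by a local cut. The polygon of a vertex cut has two points beside each end of that vertex's chord, so it crosses no distant chord. Hence $E'$ agrees with $G'+\mathrm{Cr}$ across our cut, up to rank bounded independently of $c$. This contradicts Lemma~\ref{far}.
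\end{proof}

Order the places. For each initial segment, take the inclusion-minimal minimum separating set in $G_3$ between its hubs and the later hubs. By submodularity these sets are nested. They partition $G_3$ into \emph{bags}, one per place, along cuts of rank less than $c$. If there are no places, use one bag. Then either $G_3$ has bounded rank-width, or the inner vertices $Y'$ of some bag induce very large rank-width.

\begin{claim}\label{thick}
In the second case we can obtain (3), or rebase inside $Y$ without changing $G[U]$ so that some inner vertex is not blocked.
\end{claim}
\begin{proof}
The labels of $Y'$ span dimension at most $k=2c+f+t$. Also, $G[Y']$ differs from $E[Y']$ by rank at most $k$, so it has a mixer $S'$ of size $s'$ as a vertex-minor. Choose at most $k$ vertices $Q\subseteq U$ whose rows span $G[U,Y']$.

Rebase $G[Y'\cup Q]$ inside $Y'$ to display this mixer. Apply Lemma~\ref{few} to the mixer and the original minor $L(G[Q])$. Now rebase $G$ inside $Y'$ using nondegenerate directions that give this minor as in the lemma. This preserves $G[Q]$, and hence $G[U]$. The new $L(G[S'])$ contains every vector of the mixer's system on which the boundedly many labels used vanish. So in $G[S']$,
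\begin{equation}\label{linked}
\rho(X)\ge\varepsilon\min(|X|,|S'\setminus X|)-f',
\end{equation}
where $f'$ depends only on $h,k$. The labels of $S'$ still span dimension at most $k$. We can find this rebasing within an induced subgraph of $G[Y']$ whose rank-width is just large enough.

If $\kappa(S',U)<\theta$ in $G[Y]$, return (3). Otherwise apply Lemma~\ref{thin} in $G[Y]$, preserving this connectivity and $G[U\cup S']$. Let $D'$ be the retained set, whose neighborhoods in $U\cup S'$ are distinct. Suppose every inner vertex is still blocked, and apply Lemma~\ref{pairs} afresh.

We first rule out the following configuration, when $n$ is large in terms of $d',h,k$. There is a set $D\subseteq D'$ such that the labels of $D\cup S'$ span dimension at most $d'$. There is also a set $I\subseteq D'\setminus D$ of size $n$, with pairs more than $\delta_0$ apart, such that
\[\kappa(S',I')=|I'|\quad\text{in }G[S'\cup D\cup I'],\qquad\text{for all }I'\subseteq I.\]
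Indeed, by Ramsey's theorem take large disjoint $I_1,I_2\subseteq I$ between which $\mathrm{Cr}$ is constant. A cut of small rank between them in $G[S'\cup D\cup I_1\cup I_2]$ has few vertices of $S'$ on one side, by \eqref{linked}. Moving those across separates $I_1$ or $I_2$ from $S'$ with small rank, which is impossible. So $\kappa(I_1,I_2)$ is large. Thin $D\cup S'$, preserving this connectivity and $G[U]$. At most $2^{d'}$ vertices are retained, so the matrix between $I_1$ and $I_2$ now has large rank. Their labels have changed within a space of dimension at most $d'$. This contradicts Lemma~\ref{far}.

Choose a maximal set $I_0\subseteq D'$ with pairs more than $\delta_0$ apart and linearly independent neighborhoods in $S'$. It is bounded, by the case $D=\emptyset$. Call a vertex of $D'$ \emph{ordinary} if it has a pair more than $\delta_0$ from those of $I_0$. Its neighborhood in $S'$ lies in the span of those of $I_0$. So boundedly many ordinary vertices share any one pair.

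Let $D$ be the other vertices of $D'$. By Lemma~\ref{degree}, the labels of $D\cup S'$ span a dimension $d'$ which is bounded independently of $\theta$. Therefore, in $G[S'\cup D']$, the connectivity from $S'$ to the ordinary vertices is at least $\theta-d'$. Remove $D$ while preserving it. At each step two directions preserve it, and two keep the other $z$-directions nondegenerate, so we can do both. Then choose $\theta-d'$ ordinary vertices with independent neighborhoods in $S'$. By Lemma~\ref{degree} and the choice of $\theta$, many of them have pairs far apart. They form the forbidden configuration.
\end{proof}

If an inner vertex is no longer blocked, enlarge $U$ and start again. This happens at most $n$ times. So we may assume that $G_3$ has bounded rank-width for every choice. This remains true if we record which hubs share a place, since each place lies in one bag.

\paragraph{Choosing representatives.}
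Fix a choice, and take at most $4\theta+t$ outer vertices $B'$ whose rows span the part of $E$ between outer and inner vertices. Consider an ordered tuple of at most $f$ places, with hubs $T'$. Its \emph{type} records:
\begin{itemize}
\item the neighborhood of the chords of $T_0\cup T'$, as in Lemma~\ref{same};
\item the minors on $T_0\cup T'\cup B'$ and at most $|V(H)|$ further elements, of the subgraph of $G_2$ on these terminals and the inner vertices using no other place.
\end{itemize}
By Lemma~\ref{same} and the composition formula, the type determines whether $H$ survives when the inner vertices using other places are deleted. The remaining outer vertices need not be recorded, since their rows toward the inner vertices are fixed sums of the rows of $B'$.

The number of types is bounded in terms of $\theta$, independently of $s,s'$. The first item is determined by unary data on the places, since they are far apart and we can name the boundedly many near $T_0$. The second is definable in monadic second-order logic with parity. So we can find one tuple of each occurring type in FPT time.

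Do this for every choice. Since $|U|\ge s$, some $v\in U$ is far from all these tuples and from the chords of all the sets $T_0$. Erasing its chord preserves robustness, with $g-2$ and $p+1$ in place of $g$ and $p$. It lowers weights by at most four and leaves all recorded neighborhoods unchanged. If $G$ contains $H$, then some representative tuple yields $H$. By Lemma~\ref{same} it still does after $v$ is deleted. This gives (2).
\end{proof}

\section{Completing the algorithm}

It remains to handle small separations. The boundary bound below is the one familiar from recursive understanding \cite{KT}.

\begin{proof}[Proof of Theorem~\ref{main}]
If the rank-width of $G$ is below the threshold that forces a mixer of size $s$, decide the problem directly. Otherwise find such a mixer. We maintain a set $Y_0$ with $\rho(Y_0)\le2\theta$ that contains a mixer $S$ of size $s$, starting with $Y_0=V(G)$.

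Choose at most $2\theta$ vertices $B$ outside $Y_0$ whose rows span the cut. Apply Proposition~\ref{step} to $Y=Y_0\cup B$. In outcome (1), answer yes. In outcome (2), delete $v$ and restart.

In outcome (3), one side $Y_1$ of the cut contains at most $\theta$ vertices of $B$. Rebasing inside $Y$ changes neither the cut-rank of $G$ nor that of $G[Y]$. So the choice of $B$ gives
\[\rho_G(Y_0\cap Y_1)\le\rho_{G[Y]}(Y_1)+|B\cap Y_1|\le2\theta.\]
The set $Y_0\cap Y_1$ is a proper subset of $Y_0$ and contains either $S$ or $S'\setminus B$. In the latter case, the choice of $s'$ lets us find a new mixer of size $s$ there. Continue with $Y_0\cap Y_1$.

There are at most $n$ such moves between deletions, and at most $n$ deletions. Each call performs polynomially many operations of linear algebra, submodular minimization, edge bipartization with bounded parameter, and model checking at bounded rank-width. None has an exponent depending on $H$.
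\end{proof}

\section{Conclusion}

We have not tried to optimize $d$, and the dependence on $H$ is very large. Theorem~\ref{main} concerns containment up to isomorphism, as does the conjecture in \cite{B}. We have not treated targets with prescribed vertices, for which a universal vertex-minor no longer settles the instance at once. It would also be interesting to extend the algorithm to pivot-minors. Our argument repeatedly uses the fact that two of the three ways to remove a vertex preserve a given connectivity, and pivot-minors offer only two ways.

\end{document}
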